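# The automorphism groups of free solvable groups are infinitely generated from rank three and derived length three on

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the automorphism group of the free solvable group of rank $n\ge3$ and derived length $d\ge3$ is not finitely generated. This settles all remaining cases of the finite generation question in Mal'cev's problem on these groups. The proof applies to the free groups of many product varieties, and the obstruction is visible in the tower of nilpotent quotients.

## 1. Introduction

Let $F$ be the free group on $x_1,\dots,x_n$, and let $S_{n,d}=F/F^{(d)}$ be the free solvable group of rank $n$ and derived length $d$. Mal'cev's problem on $\operatorname{Aut}(S_{n,d})$ is Problem 1.33 of the Kourovka Notebook [KN], from 1965. The list of Baumslag, Myasnikov and Shpilrain [BMS, (S1)] states it as follows.

> Describe the automorphism group of a free solvable group of finite rank. In particular, is this group finitely generated?

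### Previous results

For $n=1$ or $d=1$ the group is $GL_n(\mathbb Z)$. Call an automorphism *tame* if it is induced from $\operatorname{Aut}(F)$. The tame automorphisms form a finitely generated group.

* For $n=2$ all automorphisms are tame (Bachmuth [Ba] for $d=2$; Bachmuth, Formanek and Mochizuki [BFM] in general).
* For $d=2$ and $n\ge4$ all automorphisms are tame (Bachmuth and Mochizuki [BM2], and independently Roman'kov).
* $\operatorname{Aut}(S_{3,2})$ is not finitely generated (Bachmuth and Mochizuki [BM1]).
* For $n,d\ge3$ there are non-tame automorphisms (Gupta and Levin [GL]; Shpilrain [Sh1]). There are even automorphisms that do not lift to $S_{n,d+1}$ (Shpilrain [Sh2]).

To my knowledge, finite generation was undecided for every pair $n,d\ge3$. Non-tameness does not decide it. For example, when $n\ge4$ the automorphism groups of $F/[F'',F]$ and $F/[F'',F,F]$ are generated by the tame automorphisms and a single non-tame one (Stöhr [St]; Papistas and Kofinas, see [Ko]). In rank three, these two automorphism groups have finitely generated subgroups that are dense for the topology defined by nilpotent quotients [Ko].

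### New results

**Theorem A.** *If $n\ge3$ and $d\ge3$, then $\operatorname{Aut}(S_{n,d})$ and $\operatorname{Out}(S_{n,d})$ are not finitely generated.*

Consequently, $\operatorname{Aut}(S_{n,d})$ is finitely generated if and only if $n\le2$, or $d=1$, or $d=2$ and $n\ge4$. This answers the question in Mal'cev's problem. We do not give a full description of the group.

Theorem A is the case $R=F^{(d-1)}$, $c=2$ of the next theorem. We write $\gamma_i$ for the lower central series, so that $\gamma_2R=R'$.

**Theorem B.** *Let $n\ge3$ and $c\ge2$. Let $R\neq1$ be a fully invariant subgroup of $F$, and put $S=F/\gamma_cR$. Assume one of the following:*

1. *$R\le F''$;*
2. *$R\le F'$ and $c\ge3$;*
3. *$R\le F''(F')^p$ for some prime $p$.*

*Then $\operatorname{Aut}(S)$ is not finitely generated. Moreover, in cases 1 and 2, for every finitely generated $\Gamma\le\operatorname{Aut}(S)$ there is an $i$ such that $\Gamma$ and $\operatorname{Aut}(S)$ have different images in $\operatorname{Aut}(S/\gamma_iS)$.*

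This covers every free polynilpotent group of finite rank at least three that is not abelian-by-nilpotent. It also has the following consequence.

**Corollary C.** *Let $n\ge3$, and let $R$ be fully invariant with $F/R$ solvable.*

* *If $F/R$ is not virtually nilpotent, then $\operatorname{Aut}(F/R')$ is not finitely generated.*
* *For $c\ge3$, the group $\operatorname{Aut}(F/\gamma_cR)$ is finitely generated if and only if $F/R$ is finite.*

For free solvable groups we obtain more. Let $\operatorname{IA}(S)$ be the kernel of the action of $\operatorname{Aut}(S)$ on $S/S'$.

**Theorem D.** *Let $S=S_{n,d}$ with $n,d\ge3$.*

*(a) There is a finite-dimensional $\mathbb Q$-representation $V$ with $\dim H^1(\operatorname{Aut}(S),V)=\infty$. Also $\dim H_1(\operatorname{IA}(S),\mathbb Q)=\infty$.*

*(b) For every prime $p$, some finite-index subgroup of $\operatorname{Aut}(S)$ maps onto an infinite elementary abelian $p$-group. Hence the profinite completion of $\operatorname{Aut}(S)$ is not topologically finitely generated, and $\operatorname{Aut}(S)$ fails the congruence subgroup property.*

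*(c) $\operatorname{Aut}(S)$ is not generated by the image of $\operatorname{Aut}(S_{n,d+1})$ together with finitely many other elements.*

### Method and credit

Our proof resembles the scheme by which Papadima and Suciu [PS] obstruct finite presentability of metabelian quotients. In their argument, a finiteness property confines a graded invariant of an infinitesimal model to finitely many degrees. The invariant is a Hopf quotient $\mathfrak r/[\mathbb L,\mathfrak r]$. They show that it is nonzero in infinitely many degrees by retracting onto a free Lie algebra on two letters.

Our obstruction concerns generators of automorphism groups. The grading by commutator length used in [PS] is not preserved by automorphisms. We use the Hopf quotient $R/[R,F]$ to build a square-zero thickening of the group ring of $F/R$, and we grade it by $F/F'=\mathbb Z^n$. Finite generation would confine a certain cocycle to finitely many $GL_n(\mathbb Z)$-orbits of degrees. A computation in the free Lie ring on two letters shows that infinitely many orbits occur.

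Traces and determinants of Fox Jacobians were used as obstructions to tameness in [BGLM], [Sh1] and [Sh2], and our test automorphisms are of a kind familiar from that literature. Our logarithmic derivative is a form of the Dennis trace. Counting $GL_n(\mathbb Z)$-orbits in $\mathbb Z^n$ has a precedent in the infinite generation of mapping class groups of high-dimensional tori (Hatcher; Hsiang and Sharpe).

Throughout, $[a,b]=aba^{-1}b^{-1}$, and tensor products are over $\mathbb Z$.

## 2. A graded space of traces

A *pair* $(G,C)$ consists of a group $G$ and a central subgroup $C\le G'$. Write $H=G/G'$ additively, and let $\bar g\in H$ be the class of $g$. Let $\Bbbk$ be $\mathbb Z$ or $\mathbb Z/q$. Define $\Lambda=\Lambda_\Bbbk(G,C)$ to be the quotient of the group ring $\Bbbk G$ by the $\Bbbk$-span of the elements
$$(s-1)(g-g'),\qquad s\in C,\quad g,g'\in G,\quad \bar g=\bar g'. \tag{1}$$
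This span is a two-sided ideal, and it is homogeneous for the grading $\deg g=\bar g$. Thus $\Lambda=\bigoplus_{h\in H}\Lambda_h$ is a graded ring. Since $C\le G'$, we have $(s-1)(s'-1)=0$ in $\Lambda$ for all $s,s'\in C$.

Let $T=\bigoplus_hT_h$ be the quotient of $\Lambda$ by the additive span of all $ab-ba$. For $h\in H$ define
$$\iota_h:C\to T_h,\qquad \iota_h(s)=\text{the class of }(s-1)g,\quad\text{where }\bar g=h.$$
By (1), this is independent of $g$. It is a homomorphism, because $(ss'-1)g=(s-1)s'g+(s'-1)g$.

**Lemma 1.** *Let $h\in H$, let $B$ be a $\Bbbk$-module, and let $\chi:C\to B$ be a homomorphism. Suppose that $\chi([u,g])=0$ whenever $u,g\in G$, $\bar g=h$ and $[u,g]\in C$. Then there is a $\Bbbk$-linear map $\ell:T\to B$ that vanishes on $T_{h'}$ for $h'\ne h$ and satisfies $\ell\circ\iota_h=\chi$.*

*Proof.* The group $C\times G$ acts on $X=\{g:\bar g=h\}$ by $(s,u)\cdot g=sugu^{-1}$. If $(s,u)$ fixes $g$, then $s=[u,g]^{-1}$, so $\chi(s)=0$. We may therefore choose a point $g_0$ in each orbit and set $\ell((s,u)\cdot g_0)=\chi(s)$. Then
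$$\ell(ugu^{-1})=\ell(g),\qquad \ell(sg)=\ell(g)+\chi(s)\qquad(g\in X).$$
Extend $\ell$ by zero on $G\setminus X$, and then linearly to $\Bbbk G$. The first identity shows that $\ell$ kills all $ab-ba$. The second shows that $\ell$ kills the elements (1), and that $\ell\iota_h=\chi$. ∎

Regard $\Lambda\otimes H$ as a $\Lambda$-bimodule through the first factor. Setting $Da=a\otimes h$ for $a\in\Lambda_h$ defines a derivation $D:\Lambda\to\Lambda\otimes H$. For an invertible matrix $A$ over $\Lambda$, put
$$\operatorname{dlog}A=\operatorname{tr}(A^{-1}DA)\in T\otimes H.$$
The trace with values in $T\otimes H$ is invariant under conjugation. Hence
$$\operatorname{dlog}(AB)=\operatorname{tr}\big(B^{-1}A^{-1}(DA)B\big)+\operatorname{tr}(B^{-1}DB)=\operatorname{dlog}A+\operatorname{dlog}B. \tag{2}$$
The constructions $\Lambda$, $T$, $\iota_h$ and $\operatorname{dlog}$ are natural for homomorphisms of pairs and for reduction of coefficients.

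## 3. The finiteness obstruction

In Sections 3–6 we assume the hypotheses of Theorem B. Take $\Bbbk=\mathbb Z$ in cases 1 and 2, and $\Bbbk=\mathbb Z/p$ in case 3. We use the pair
$$G=F/[R,F],\qquad C=R/[R,F],$$
for which $H=F/F'=\mathbb Z^n$. We denote elements of $F$ and their images by the same letters.

Since $\gamma_cR\le[R,F]$, the group $G$ is a quotient of $S$. Every endomorphism of $S$ lifts to an endomorphism of $F$, and the lift preserves $R$ and $[R,F]$. So $\operatorname{Aut}(S)$ acts on $(G,C)$. It therefore acts on $\Lambda$, $T$ and $H$, and diagonally on $T\otimes H$. We have $\varphi(T_h)=T_{\varphi(h)}$.

Let $\partial_i:F\to\Lambda$ be the images of the Fox derivatives. They are determined by
$$\partial_ix_j=\delta_{ij},\qquad\partial_i(uv)=\partial_iu+u\,\partial_iv.$$

**Lemma 2.** *Each $\partial_i:F\to\Lambda$ factors through $S$.*

*Proof.* The Fox derivative with values in $\Bbbk H$ is additive on $F'$. It therefore vanishes on $F''$, and on $F''(F')^p$ in case 3. For $w$ in these subgroups, $\partial_iw$ is thus a linear combination of differences $g-g'$ with $\bar g=\bar g'$. By (1),
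$$(s-1)\,\partial_iw=0\qquad(s\in C). \tag{3}$$
Elements $a,b\in R$ are central in $\Lambda$, so
$$\partial_i[a,b]=(1-aba^{-1})\partial_ia+(a-[a,b])\partial_ib=(1-b)\partial_ia+(a-1)\partial_ib .$$
In cases 1 and 3, both terms vanish by (3). In case 2, take $a\in R'$. Then $a=1$ in $\Lambda$ and $a\in F''$, so both terms again vanish.

The map $\partial_i$ is additive on $[R,F]$. It therefore vanishes on $R'$ in cases 1 and 3, and on $\gamma_3R$ in case 2. In all cases $\partial_i(uw)=\partial_iu$ for $u\in F$ and $w\in\gamma_cR$. ∎

Each $\varphi\in\operatorname{Aut}(S)$ now has a Jacobian $J(\varphi)=(\partial_j\varphi(x_i))_{i,j}$ over $\Lambda$. Fox's chain rule, applied to lifts to $F$, gives
$$J(\varphi\psi)=\varphi(J(\psi))\,J(\varphi).$$
Applying it to $\varphi\varphi^{-1}$ and $\varphi^{-1}\varphi$ shows that $\varphi(J(\varphi^{-1}))$ is a two-sided inverse of $J(\varphi)$. Define
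$$\theta(\varphi)=\operatorname{dlog}J(\varphi)\in T\otimes H.$$
By (2) and naturality, $\theta$ is a cocycle:
$$\theta(\varphi\psi)=\theta(\varphi)+\varphi\,\theta(\psi). \tag{4}$$

Write $\theta_h$ for the component of $\theta$ in $T_h\otimes H$. Let $\operatorname{div}h$ be the greatest common divisor of the coordinates of $h$, with $\operatorname{div}0=0$. For $N\ge0$ put
$$A_N=\{\varphi\in\operatorname{Aut}(S):\ \theta_h(\varphi)=0\text{ whenever }\operatorname{div}h>N\}.$$

**Proposition 3.** *The sets $A_N$ form an ascending chain of subgroups with union $\operatorname{Aut}(S)$. In particular, every finitely generated subgroup lies in some $A_N$.*

*Proof.* The function $\operatorname{div}$ is $GL_n(\mathbb Z)$-invariant. Hence $\bigoplus_{\operatorname{div}h\le N}T_h\otimes H$ is an $\operatorname{Aut}(S)$-submodule. By (4), its preimage $A_N$ is a subgroup. Each $\theta(\varphi)$ has only finitely many nonzero components, so the union is the whole group. ∎

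## 4. Non-vanishing, via the free Lie ring on two letters

Write $x=x_1$, $y=x_2$, $z=x_3$ and $e=\bar x$. Let $e^*:H\to\mathbb Z$ be the first coordinate. Put $E=\langle y,z\rangle$, and let $\pi:F\to E$ be the retraction that kills the other generators.

We use the theorems of Magnus and Witt [MKS, Chapter 5]:

* The Lie ring $\bigoplus_i\gamma_iE/\gamma_{i+1}E$ is the free Lie ring $L=\bigoplus_i L_i\subset\mathbb Z\langle Y,Z\rangle$.
* Let $\mu$ be the expansion $y\mapsto1+Y$, $z\mapsto1+Z$. Then $w\in\gamma_iE$ if and only if $\mu(w)-1$ has no terms of degree less than $i$.

We also need that $\operatorname{ad}Y$ is injective on $L_i$ for $i\ge2$. Indeed, a homogeneous polynomial of degree $i$ commuting with $Y$ is a multiple of $Y^i$, whereas elements of $L_i$ vanish at $Z=0$.

Every homomorphism $F\to E$ is an endomorphism of $F$, so it maps $R$ into $R\cap E$. Since $F$ embeds in $E$, we have $R\cap E\ne1$. Let $m$ be the largest integer with $R\cap E\le\gamma_mE$. Then $m\ge2$, because $R\cap E=\pi(R)\le E'$. We record that
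$$f(R)\le\gamma_mE\quad\text{for every homomorphism }f:F\to E. \tag{5}$$

The image $\mathfrak r$ of $R\cap E$ in $L_m$ is a nonzero free abelian group. Choose a surjection $\lambda:\mathfrak r\to\mathbb Z$, and define
$$\chi:R\to\mathbb Z,\qquad\chi(s)=\lambda\big(\pi(s)\bmod\gamma_{m+1}E\big).$$
This homomorphism kills $[R,F]$, so it is defined on the Hopf quotient $C$. Fix $r\in R\cap E$ with $\chi(r)=1$.

**Lemma 4.** *Let $j\ge1$. If $u,g\in F$, $\bar g=je$ and $[u,g]\in R$, then $\chi([u,g])=0$.*

*Proof.* We have $\pi(g)\in E'$. If $m=2$, then $\pi([u,g])\in\gamma_3E$ and we are done. Assume $m\ge3$.

*Step 1: reduction to the commutator subgroup.* Write $\bar u=(a_1,\dots,a_n)$. For $i\ge2$, consider the homomorphism $F\to E$ that sends $x\mapsto y$ and $x_i\mapsto z$ and kills the other generators. The image of $[u,g]$ has class $ja_i[Z,Y]$ in $L_2$. By (5), $a_i=0$. Hence
$$v=u^jg^{-a_1}\in F'.$$
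We have $[v,g]=[u^j,g]\equiv[u,g]^j \pmod{[R,F]}$. So $[v,g]\in R$ and $\chi([v,g])=j\chi([u,g])$. It suffices to prove $\chi([v,g])=0$.

*Step 2: deforming the retraction.* For $t\in\mathbb Z$, let $f_t:F\to E$ send $x$ to $y^t$ and agree with $\pi$ on the other generators. Thus $f_0=\pi$.

Let $t\ne0$. The class of $f_t(g)$ in $L_1$ is $tjY\ne0$. Suppose $f_t(v)\in\gamma_iE\setminus\gamma_{i+1}E$. Then $i\ge2$, so $[f_t(v),f_t(g)]$ has nonzero class in $L_{i+1}$. By (5), $i+1\ge m$. Therefore
$$f_t(v)\in\gamma_{m-1}E\qquad\text{for all }t\ne0.$$

*Step 3: specializing to $t=0$.* Take the Magnus expansion of $v$ under $x_i\mapsto1+X_i$. The series $\mu(f_t(v))$ is obtained from it by the substitution
$$X_1\mapsto\sum_{i\ge1}\binom ti Y^i,\qquad X_2\mapsto Y,\qquad X_3\mapsto Z,\qquad X_i\mapsto0\ \ (i>3).$$
Each coefficient of $\mu(f_t(v))$ is thus a polynomial in $t$. The coefficients in degrees $1,\dots,m-2$ vanish at all nonzero integers, so they vanish at $t=0$. Hence $\pi(v)\in\gamma_{m-1}E$.

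Since $\pi(g)\in\gamma_2E$, we get $\pi([v,g])\in\gamma_{m+1}E$. So $\chi([v,g])=0$. ∎

## 5. Infinite generation

For $k\ge1$, let $\alpha_k$ be the endomorphism of $F$ given by
$$\alpha_k(x)=x^{k+1}rx^{-k},\qquad\alpha_k(x_i)=x_i\quad(i\ge2).$$

**Lemma 5.** *The endomorphism $\alpha_k$ induces an automorphism of $S$, and*
$$\theta(\alpha_k)=-\sum_{j=1}^k\iota_{je}(r)\otimes je. \tag{6}$$

*Proof.* Define $\beta_k$ in the same way, with $r^{-1}$ in place of $r$. Both maps fix $r$ and induce the identity on $F/R$. The conjugation action of $F$ on $R/R'$ factors through $F/R$, so
$$\alpha_k\beta_k(x)=\alpha_k(x)\cdot\alpha_k(x)^kr^{-1}\alpha_k(x)^{-k}\equiv\alpha_k(x)\cdot x^kr^{-1}x^{-k}=x\pmod{R'}.$$
The same holds for $\beta_k\alpha_k$. Thus both composites induce the identity on $F/R'$.

They then induce the identity on $F/R$ and on every $\gamma_iR/\gamma_{i+1}R$, so they induce automorphisms of $S$. Hence so does $\alpha_k$.

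The matrix $J(\alpha_k)$ is upper triangular with diagonal $(a,1,\dots,1)$. Since $\partial_1r=0$ and $r$ is central in $\Lambda$,
$$a=(1+x+\dots+x^k)-x^{k+1}r\,(x^{-1}+\dots+x^{-k})=1-(r-1)(x+\dots+x^k).$$
As $(r-1)^2=0$, we have $a^{-1}=1+(r-1)(x+\dots+x^k)$. Therefore
$$a^{-1}Da=Da=-\sum_{j=1}^k(r-1)x^j\otimes je,$$
which gives (6). ∎

**Proof of the first assertion of Theorem B.** Given $N$, choose $k>N$ that is nonzero in $\Bbbk$. By Lemma 4, we may apply Lemma 1 with $h=ke$ and with $\chi$ reduced to $\Bbbk$. We obtain $\ell:T\to\Bbbk$, supported on $T_{ke}$, with $\ell(\iota_{ke}(r))=1$. By (6),
$$(\ell\otimes e^*)\,\theta(\alpha_k)=-k\ne0.$$
Hence $\theta_{ke}(\alpha_k)\ne0$, and $\alpha_k\notin A_N$. Every $A_N$ is therefore a proper subgroup. By Proposition 3, $\operatorname{Aut}(S)$ is not finitely generated. ∎

**Proof of Theorem A.** Take $R=F^{(d-1)}\le F''$ and $c=2$. The assertion for $\operatorname{Out}$ follows because $\operatorname{Inn}(S_{n,d})$ is finitely generated. ∎

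**Proof of Corollary C.** Groves [Gr] proved that if a solvable variety contains none of the varieties $\mathfrak A_p\mathfrak A$, then its finitely generated groups are virtually nilpotent. Here $\mathfrak A_p\mathfrak A$ consists of the groups whose derived subgroup is abelian of exponent dividing the prime $p$. So if $F/R$ is not virtually nilpotent, the variety it generates contains some $\mathfrak A_p\mathfrak A$. Then $R\le F''(F')^p$, and case 3 of Theorem B applies.

Now let $c\ge3$. If $R\le F'$, then $F/R$ is infinite and case 2 applies. Otherwise $R$ contains a nontrivial power of $x$, so $F/R$ has finite exponent. Being finitely generated and solvable, it is finite. Then $F/\gamma_cR$ is polycyclic, and automorphism groups of polycyclic groups are finitely presented (Auslander [Au]). ∎

## 6. The obstruction in nilpotent quotients

We prove the second assertion of Theorem B. Here $\Bbbk=\mathbb Z$.

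Fix a prime $p$. Let $\hat F$ and $\hat E$ be the pro-$p$ completions, let $\hat R$ be the closure of $R$ in $\hat F$, and put $\hat H=\mathbb Z_p^n$. The image of $\pi(\hat R)$ in $L_m\otimes\mathbb Z_p$ is $\mathfrak r\otimes\mathbb Z_p$. Hence $\chi$ extends to a continuous homomorphism $\hat R\to\mathbb Z_p$, which kills $[\hat R,\hat F]$.

The theorems of Magnus and Witt hold over $\mathbb Z_p$ for the closed lower central series of $\hat E$ (Lazard [La]). The homomorphisms used in Lemma 4 extend continuously to $\hat F$, and by (5) they map $\hat R$ into $\gamma_m\hat E$. The three steps of that proof therefore apply unchanged, now with $a_i\in\mathbb Z_p$ and with polynomials in $\mathbb Q_p[t]$. They give
$$u,g\in\hat F,\quad\bar g=je\ \ (j\ge1),\quad[u,g]\in\hat R\quad\Longrightarrow\quad\chi([u,g])=0. \tag{7}$$

Let $\Gamma\le\operatorname{Aut}(S)$ be finitely generated, say $\Gamma\le A_N$. Choose a power $k$ of $p$ with $k>N$, and put $q=pk$.

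**Claim.** There is an open normal subgroup $U$ of $\hat F$, with image $\bar U\le q\hat H$, that has the following property. If $u,g\in\hat F$ and $s\in\hat R$ satisfy $\bar g\in ke+\bar U$ and $[u,g]\in sU$, then $\chi(s)\equiv0\pmod q$.

To prove this, take a descending sequence of open normal subgroups with trivial intersection and with images in $q\hat H$. Suppose each has a counterexample $(u,g,s)$. By compactness, these triples have an accumulation point. It satisfies $\bar g=ke$, $[u,g]=s\in\hat R$ and $\chi(s)\not\equiv0\pmod q$. This contradicts (7), and the claim follows.

Let $P=\hat F/[\hat R,\hat F]U$, a finite $p$-group, and let $C_P$ be the image of $\hat R$ in $P$. There is a natural map of pairs $(G,C)\to(P,C_P)$, and $P/P'=\hat H/\bar U$.

The claim with $u=1$ shows that $\chi$ induces a homomorphism $C_P\to\mathbb Z/q$. The full claim shows that Lemma 1 applies to this homomorphism, with $h$ the image of $ke$. We obtain a functional $\ell$ on the trace space of $\Lambda_P=\Lambda_{\mathbb Z/q}(P,C_P)$. Also, $e^*$ induces a map $P/P'\to\mathbb Z/q$.

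Let $J_P(\varphi)$ be the image of $J(\varphi)$ over $\Lambda_P$, and put
$$\Phi(\varphi)=(\ell\otimes e^*)\operatorname{dlog}J_P(\varphi)\in\mathbb Z/q.$$
By naturality, $\Phi(\varphi)$ is a linear function of the components $\theta_h(\varphi)$ with $h\equiv ke\pmod{qH}$. Every such $h$ is nonzero and divisible by $k$, so $\operatorname{div}h>N$. Hence $\Phi$ vanishes on $\Gamma$. On the other hand, (6) gives $\Phi(\alpha_k)=-k$, which is nonzero in $\mathbb Z/q$.

Finally, $w\mapsto((\partial_1w,\dots,\partial_nw),w)$ is a homomorphism from $S$ to the finite $p$-group $\Lambda_P^n\rtimes P$. It kills some $\gamma_iS$. So $J_P(\varphi)$, and with it $\Phi(\varphi)$, depends only on the automorphism that $\varphi$ induces on $S/\gamma_iS$. No element of $\Gamma$ therefore agrees with $\alpha_k$ on $S/\gamma_iS$. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem D

Now let $R=F^{(d-1)}$, $c=2$ and $\Bbbk=\mathbb Z$. Put $Q=F/R=S_{n,d-1}$. In this section we use two further published results.

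* **Mal'cev [Ma].** Two commuting elements of a free solvable group either both lie in the last nontrivial term of the derived series, or are powers of a common element.
* **Wegner [We].** Solvable groups satisfy the Farrell–Jones conjecture. In particular, if $\Pi$ is torsion-free and solvable, then $K_1(\mathbb Z\Pi)$ is generated by the units $\pm g$ with $g\in\Pi$.

For the pair $(\Pi,1)$ we have $\Lambda=\mathbb Z\Pi$. The map $\operatorname{dlog}$ is compatible with stabilization of matrices, so by (2) it factors through $K_1(\mathbb Z\Pi)$. Also $\operatorname{dlog}(\pm g)=1\otimes\bar g$. Free solvable groups are torsion-free, so we obtain:

$$\text{if }\Pi\text{ is free solvable, then }\operatorname{dlog}\text{ over }\mathbb Z\Pi\text{ takes values in }T_0\otimes H. \tag{8}$$

**Proof of (c).** The Fox derivatives $F\to\mathbb ZS$ are additive on $F^{(d)}$, so they factor through $S_{n,d+1}$. As in Section 3, an automorphism of $S_{n,d+1}$ has an invertible Jacobian over $\mathbb ZS$. The map of pairs $(S,1)\to(G,C)$ carries this matrix to $J(\varphi)$, where $\varphi$ is the induced automorphism of $S$. By (8), $\varphi\in A_0$.

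The subgroup generated by $A_0$ and finitely many other elements lies in some $A_N$, which is proper. ∎

**Infinitely many cocycles with values in one module.** Let $h\ne0$. Suppose $u,g\in G$ satisfy $\bar g=h$ and $[u,g]\in C$. Their images in $Q$ commute, and the image of $g$ lies outside $Q'$. Since $d-1\ge2$, Mal'cev's theorem shows that these images are powers of a common element. As $C$ is central, $[u,g]=1$.

Lemma 1, applied to the identity map of $C$, now shows that $\iota_h$ is injective.

The kernel of the surjection $\Lambda\to\mathbb ZQ$ is spanned by the elements $(s-1)g$ with $s\in C$. So the induced map of trace spaces has kernel $\iota_h(C)$ in degree $h$. Since $H$ is free abelian, (8) for $Q$ gives $\theta_h(\varphi)\in\iota_h(C)\otimes H$. For $j\ge1$ we may therefore define
$$\Theta_j(\varphi)=\sum_{\operatorname{div}h=j}(\iota_h\otimes1)^{-1}\theta_h(\varphi)\ \in\ C\otimes H.$$

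We have $\varphi\,\iota_h(s)=\iota_{\varphi(h)}(\varphi(s))$. Together with (4), this shows that each $\Theta_j$ is a cocycle. For fixed $\varphi$, only finitely many $\Theta_j(\varphi)$ are nonzero. By (6),
$$(\chi\otimes e^*)\,\Theta_j(\alpha_k)=\begin{cases}-j,&j\le k,\\0,&j>k.\end{cases} \tag{9}$$

Let $W$ be the image of $C$ in the finitely generated nilpotent group $G/\gamma_{m+1}G$. It is a finitely generated abelian group on which $\operatorname{Aut}(S)$ acts. The map $\chi$ factors through $W$, because $\pi([R,F]\gamma_{m+1}F)\le\gamma_{m+1}E$. From now on we regard $\Theta_j$ as taking values in $W\otimes H$.

The automorphism $\alpha_k$ acts on $G$ by $g\mapsto g\,r^{e^*(\bar g)}$. So it lies in $\operatorname{IA}(S)$ and acts trivially on $W\otimes H$.

**Proof of (a).** Let $V=W\otimes H\otimes\mathbb Q$. Suppose a finite rational combination $\sum b_j\Theta_j$ restricts to a coboundary on $\operatorname{IA}(S)$. Since $\alpha_k$ acts trivially on $V$, the combination vanishes at every $\alpha_k$. By (9), $\sum_{j\le k}jb_j=0$ for all $k$, so all $b_j$ are zero. Hence both $H^1(\operatorname{Aut}(S),V)$ and $H^1(\operatorname{IA}(S),V)$ are infinite-dimensional.

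The group $\operatorname{IA}(S)$ acts trivially on each $\gamma_iG/\gamma_{i+1}G$. So $V$ has a finite filtration whose factors are trivial one-dimensional $\operatorname{IA}(S)$-modules. The long exact cohomology sequences force $H^1(\operatorname{IA}(S),\mathbb Q)$ to be infinite-dimensional. The same then holds for $H_1(\operatorname{IA}(S),\mathbb Q)$. ∎

**Proof of (b).** Let $V_p=W\otimes H\otimes\mathbb Z/p$. This module is finite, so the kernel $\Gamma_p$ of the action on it has finite index in $\operatorname{Aut}(S)$. It contains every $\alpha_k$. The cocycles $\Theta_j$ restrict to a homomorphism
$$\Gamma_p\to\bigoplus_{j\ge1}V_p.$$
By (9), the image has nonzero projection to the $j$-th summand whenever $p\nmid j$. The image is therefore an infinite elementary abelian $p$-group.

It follows that $\Gamma_p$ has uncountably many subgroups of index $p$. A topologically finitely generated profinite group has only finitely many open subgroups of each index, which proves the assertion about the profinite completion.

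Finally, a congruence subgroup is one that contains the kernel of the action on some finite characteristic quotient of $S$. There are only countably many of these, so some finite-index subgroup is not a congruence subgroup. ∎

## References

[Au] L. Auslander, The automorphism group of a polycyclic group, *Ann. of Math.* 89 (1969).

[Ba] S. Bachmuth, Automorphisms of free metabelian groups, *Trans. Amer. Math. Soc.* 118 (1965).

[BFM] S. Bachmuth, E. Formanek, H. Y. Mochizuki, IA-automorphisms of certain two-generator torsion-free groups, *J. Algebra* 40 (1976).

[BM1] S. Bachmuth, H. Y. Mochizuki, The nonfinite generation of Aut(G), G free metabelian of rank 3, *Trans. Amer. Math. Soc.* 270 (1982).

[BM2] S. Bachmuth, H. Y. Mochizuki, Aut(F) → Aut(F/F″) is surjective for free group F of rank ≥ 4, *Trans. Amer. Math. Soc.* 292 (1985).

[BMS] G. Baumslag, A. Myasnikov, V. Shpilrain, *Open problems in combinatorial group theory*, online list, shpilrain.ccny.cuny.edu/gworld/problems/probsol.html.

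[BGLM] R. M. Bryant, C. K. Gupta, F. Levin, H. Y. Mochizuki, Non-tame automorphisms of free nilpotent groups, *Comm. Algebra* 18 (1990).

[Gr] J. R. J. Groves, Varieties of soluble groups and a dichotomy of P. Hall, *Bull. Austral. Math. Soc.* 5 (1971).

[GL] C. K. Gupta, F. Levin, Tame range of automorphism groups of free polynilpotent groups, *Comm. Algebra* 19 (1991).

[KN] E. I. Khukhro, V. D. Mazurov (eds.), *Unsolved Problems in Group Theory: The Kourovka Notebook*.

[Ko] C. E. Kofinas, Automorphisms of a free centre-by-centre-by-metabelian group of rank 3, arXiv:2603.27648 (2026).

[La] M. Lazard, Sur les groupes nilpotents et les anneaux de Lie, *Ann. Sci. École Norm. Sup.* 71 (1954).

[MKS] W. Magnus, A. Karrass, D. Solitar, *Combinatorial Group Theory*, Interscience, 1966.

[Ma] A. I. Mal'cev, On free solvable groups, *Dokl. Akad. Nauk SSSR* 130 (1960).

[PS] S. Papadima, A. I. Suciu, Infinitesimal finiteness obstructions, *J. London Math. Soc.* 99 (2019).

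[Sh1] V. Shpilrain, Automorphisms of F/R′ groups, *Internat. J. Algebra Comput.* 1 (1991).

[Sh2] V. Shpilrain, Non-commutative determinants and automorphisms of groups, *Comm. Algebra* 25 (1997).

[St] E. Stöhr, On automorphisms of free centre-by-metabelian groups, *Arch. Math.* 48 (1987).

[We] C. Wegner, The Farrell–Jones conjecture for virtually solvable groups, *J. Topol.* 8 (2015).
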